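\documentclass[11pt]{amsart}

\usepackage{times}
\usepackage{natbib}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{algorithm, algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}
\usepackage[margin=3cm]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\An}{\mathrm{An}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\lMin}{\lambda_{\min}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}
\newtheorem*{remark}{Remark}
\setlist[enumerate]{label={\rm(\roman*)}}

\title{High Dimensional Causal Effects Without Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
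We study total causal effects in linear structural equation models with non-Gaussian errors when the graph and the causal ordering are unknown. Existing high-dimensional guarantees assume a sparse graph and a minimum signal strength. We show that neither is needed. Suppose the $p$ variables have tails of order $\exp(-|x|^\alpha)$ for some $\alpha>1$ and the errors are bounded away from Gaussian. Once the sample size $n$ exceeds a constant multiple of $\log p$, each total effect can be estimated at rate $n^{-1/2}$, and all of them simultaneously at rate $(\log p/n)^{1/2}$. The graph may be complete and unfaithful, the covariance matrix may be arbitrarily ill-conditioned, and Gaussian confounding and measurement error are allowed. The estimator takes $O(np^2\log n)$ operations and comes with uniformly valid confidence intervals. We also give simultaneous intervals that remain valid under any number of independent hidden causes and have length $(\log p/n)^{1/4}$ when these are absent. All of these rates are optimal. The method regresses with a contour integral of a tilted covariance matrix, to which weak confounders contribute exactly zero.
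\end{abstract}

\maketitle

\section{Introduction}

High-dimensional causal discovery in linear non-Gaussian models has relied on sparsity of the underlying graph. This paper shows that total causal effects can be learned without it. Non-Gaussianity and light tails suffice to estimate every total effect at the parametric rate from a sample whose size is logarithmic in the number of variables.

In the linear non-Gaussian acyclic model (LiNGAM) of \citet{shimizu2006}, a vector $Y\in\R^p$ solves $Y=BY+\eps$. The support of $B$ is a directed acyclic graph (DAG), and the errors are independent and non-Gaussian. The entry $\pi_{vu}$ of $\Pi=(I-B)^{-1}$ is the total effect of $u$ on $v$, that is, the change in the mean of $Y_v$ when an intervention raises $Y_u$ by one unit. Predicting such changes is a principal reason for learning the graph \citep{maathuis2009}.

\citet{wang2018} established consistent graph recovery with $p>n$. They assume log-concave errors, a bounded in-degree, an eigenvalue bound and a strong form of parental faithfulness, and they require $\log p=o(n^{1/(2K)})$ when moments of order $K$ are used. For sub-Gaussian errors, \citet{oh2025} removed faithfulness and obtained the optimal dependence $n\asymp J\log(p/J)$ on the in-degree $J$. \citet{oh2026} treat graphs with feedback, under eigenvalue and separation conditions. These methods search over sparse adjustment sets. Without sparsity, one can turn to independent component analysis, but estimating its directions in Euclidean norm takes a sample size of order at least $p$ \citep{auddy2023}.

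Graph recovery also needs a minimum signal strength, so it does not provide uniformly valid inference for effects. Under faithfulness alone such inference is impossible \citep{robins2003}; see \citet{zhao2026} for recent lower bounds in Gaussian models. Intervals that account for an unknown structure have been developed for equal error variances \citep{strieder2023} and through confidence sets of orderings \citep{wang2023}. We are not aware of a published guarantee for dense graphs with $p\gg n$. The difficulty there is that two variables may share very many ancestors, each too weak to detect, whose joint confounding is of order one.

Our main result, Theorem~\ref{thm:main}, gives an estimator with
\[
|\hat\pi_{vu}-\pi_{vu}|=O_P(n^{-1/2}),\qquad
\max_{u,v}|\hat\pi_{vu}-\pi_{vu}|=O_P\{(\log p/n)^{1/2}\},
\]
uniformly over all DAGs and all edge weights compatible with a tail bound on the observed variables. No degree, faithfulness, edge strength or eigenvalue condition is imposed. Theorem~\ref{thm:clt} adds asymptotic normality. Strong non-Gaussian hidden causes can make effects unidentifiable \citep{hoyer2008}, yet our simultaneous intervals keep their coverage in that case too. Theorem~\ref{thm:lower} shows that the rates are optimal. It also shows that direct effects can require exponentially many observations in the same model class, so the choice of total effects as the target is essential.

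The method integrates the Hessian of the logarithm of the moment generating function around a circle in the complex plane. An error term contributes only if its own generating function has a zero inside the circle, and only boundedly many do. Several ingredients come from earlier work. Such Hessians are used for source separation by \citet{yeredor2000} and \citet{goyal2014}. When the roles of the variables are known, \citet{mackey2018} and \citet{jin2025} use a non-Gaussian treatment error to make moment conditions insensitive to confounding up to a finite order. A zero of a generating function gives a function whose mean vanishes under every shift; see, e.g., \citet[Appendix~B.7]{xiao2026}. We claim no novelty for that fact or for using such a function as an instrument. Our recursion is in the spirit of DirectLiNGAM \citep{shimizu2011}, with adjustment sets of bounded size as in \citet{wang2018}. What is new is the identity of Theorem~\ref{thm:identity} and its use to reduce an arbitrary unknown DAG to regressions of bounded size.

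\section{Identification of total effects}

\subsection{Generative model and notation}

Let $G$ be a DAG on $V=\{1,\dots,p\}$, with $p\ge2$. Write $\an(u)$ for the ancestors of $u$ and $\An(u)=\an(u)\cup\{u\}$. Let $B=(\beta_{vu})$ vanish unless $u\to v$ is an edge, and put $\Pi=(\pi_{vu})=(I-B)^{-1}$. Then $\pi_{uu}=1$, and $\pi_{vu}=0$ unless $u\in\An(v)$. Every principal submatrix of $\Pi$ is unit triangular after reordering.

We observe $n$ independent copies of
\begin{equation}\label{eq:model}
Y=\Pi\eps+\Gamma h+Z .
\end{equation}
The errors $\eps_1,\dots,\eps_p$, the hidden sources $h_1,\dots,h_q$ and the vector $Z\in\R^p$ are mutually independent and centered. The number $q$ and the matrix $\Gamma\in\R^{p\times q}$ are arbitrary, and the coordinates of $Z$ may be dependent. The LiNGAM is the case $\Gamma=0$, $Z=0$. A hidden term in the structural equations enters \eqref{eq:model} multiplied by $\Pi$, and a measurement error enters unchanged.

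We write $\Pi_k$ and $\Gamma_l$ for columns and $e_v$ for a coordinate vector. For a random variable $\xi$, let $F_\xi(s)=\E e^{s\xi}$, $s\in\mathbb C$, and abbreviate $F_u=F_{Y_u}$. Zeros are counted with multiplicity.

\subsection{Non-Gaussianity}

Fix $\alpha>1$, $M>1$ and $\nu>0$.

\begin{condition}\label{con:tail}
For every $v$, $\E\exp(|Y_v|^\alpha)\le M$.
\end{condition}

\begin{condition}\label{con:nongauss}
For every $v$ and every $\sigma\ge0$, the Wasserstein-$1$ distance between the law of $\eps_v$ and $N(0,\sigma^2)$ is at least $\nu$.
\end{condition}

The choice $\alpha=2$ gives sub-Gaussian variables. Densities are not required, and the graph is unrestricted. For example, with identically distributed uniform errors and $\Gamma=0$, $Z=0$, suitable fixed constants cover every unit triangular $\Pi$ whose rows obey a given bound on their Euclidean norm.

By Jensen's inequality, each independent centered summand of $Y_v$ inherits the bound in Condition~\ref{con:tail}. This applies to $\pi_{vk}\eps_k$, $\Gamma_{vl}h_l$ and $Z_v$, and in particular to $\eps_v$. Their generating functions are therefore entire.

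\begin{lemma}\label{lem:zero}
There is a finite $\rho=\rho(\alpha,M,\nu)$ such that, under Conditions~\ref{con:tail} and \ref{con:nongauss}, every $F_{\eps_v}$ has a zero in $|s|<\rho$.
\end{lemma}

The proof, in Appendix~\ref{app:zero}, is by compactness. The appendix also gives an explicit $\rho$ for sub-Gaussian errors with a cumulant of order at least three bounded away from zero. We fix one valid $\rho$.

\begin{condition}\label{con:Z}
For every $v$, the function $F_{Z_v}$ has no zero in $|s|\le2\rho$.
\end{condition}

Condition~\ref{con:Z} concerns only the marginals of $Z$. It holds if $Z_v$ is Gaussian. It holds if $|Z_v|\le1/(2\rho)$, since $e^{sZ_v}$ then has positive real part. It is preserved under independent sums.

Let $\PP$ be the class of models \eqref{eq:model} that satisfy Conditions~\ref{con:tail}--\ref{con:Z}, and let $\PP_0\subset\PP$ consist of those with $\Gamma=0$ and $Z=0$. Call a node $u$ \emph{clean} if none of the functions $F_{\Gamma_{jl}h_l}$, with $j\in\An(u)$ and $l\le q$, has a zero in $|s|<2\rho$. Ancestors of a clean node are clean. All nodes are clean if $\Gamma=0$, and also if each hidden contribution $\Gamma_{jl}h_l$ is Gaussian or bounded by $1/(2\rho)$, however many there are.

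Throughout, a constant is a positive number that depends only on $(\alpha,M,\nu,\rho)$. The constants $C$ and $c$ may change from line to line.

\subsection{Residue covariance}

Tilting the law of $Y$ by $e^{sY_u}$ gives the complex covariance matrix
\begin{equation}\label{eq:tilt}
\Sigma_u(s)=\frac{\E(YY^Te^{sY_u})}{F_u(s)}-\frac{\E(Ye^{sY_u})\,\E(Ye^{sY_u})^T}{F_u(s)^2}.
\end{equation}
If $F_u$ has no zero on the circle $|s|=r$, define the \emph{residue covariance}
\begin{equation}\label{eq:T}
T^{(u,r)}=-\frac1{2\pi i}\oint_{|s|=r}s\,\Sigma_u(s)\,ds .
\end{equation}
Its $(j,l)$ entry depends only on the law of $(Y_u,Y_j,Y_l)$. We write $T$ when $u$ and $r$ are clear.

\begin{theorem}\label{thm:identity}
Consider a model in $\PP$, a node $u$, and $r\in[\rho,2\rho]$ such that $F_u$ has no zero on $|s|=r$. Let $d_k$ and $d'_l$ be the numbers of zeros of $F_{\pi_{uk}\eps_k}$ and $F_{\Gamma_{ul}h_l}$ in $|s|<r$. Then $d_u\ge1$ and
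\begin{equation}\label{eq:identity}
T^{(u,r)}=\sum_{k:\,d_k>0}d_k\,\frac{\Pi_k\Pi_k^T}{\pi_{uk}^2}+\sum_{l:\,d'_l>0}d'_l\,\frac{\Gamma_l\Gamma_l^T}{\Gamma_{ul}^2}.
\end{equation}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:zero} and $\pi_{uu}=1$ give $d_u\ge1$. The matrix $\Sigma_u(s)$ is the Hessian of $t\mapsto\log\E e^{t^TY}$ at $t=se_u$, so it is additive over the independent summands in \eqref{eq:model}. By Condition~\ref{con:Z}, the contribution of $Z$ is holomorphic on $|s|\le r$ and integrates to zero.

Every other summand has the form $x\xi$, with $x\in\R^p$ fixed and $\xi$ scalar. It contributes $xx^T(F_\xi'/F_\xi)'(x_us)$. If $x_u=0$, this is constant in $s$ and integrates to zero. Otherwise its only singularities are the points $s_0$ at which $F_\xi(x_us)$ vanishes. Near a zero of order $d$,
\[
(F_\xi'/F_\xi)'(x_us)=-\frac{d}{x_u^2(s-s_0)^2}+\text{a holomorphic function}.
\]
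After multiplication by $s$ the residue is $-d/x_u^2$. The residue theorem gives \eqref{eq:identity}.
\end{proof}

Thus $T$ is real and positive semidefinite. It is the covariance matrix of a model in which $Z$ and every source with a small effect on $u$ have been deleted, while $\eps_u$ is kept. Ordinary regression adjustment can now be applied to $T$.

\begin{corollary}\label{cor:adjust}
In the setting of Theorem~\ref{thm:identity}, let $u\in S\subseteq\An(u)$ and $v\in V$.
\begin{enumerate}
\item Every $w\in\R^p$ supported on $S$ satisfies $(\pi_{vu}-w_u)^2\le(e_v-w)^TT(e_v-w)$.
\item If $T_{SS}$ is invertible and $|S|=\rank(T)$, then $\pi_{vu}=(T_{SS}^{-1}T_{Sv})_u$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:identity}, $T\succeq\Pi_u\Pi_u^T$. Since $\pi_{ju}=0$ for $j\in\an(u)$, we have $(e_v-w)^T\Pi_u=\pi_{vu}-w_u$, which proves (i). For (ii), take $w_S=T_{SS}^{-1}T_{Sv}$. The right side in (i) is then the Schur complement $T_{vv}-T_{vS}T_{SS}^{-1}T_{Sv}$, which vanishes because $T_{SS}$ has the same rank as $T$.
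\end{proof}

The next lemma, proved in Appendix~\ref{app:geometry}, shows that these regressions are small and well conditioned whatever the graph.

\begin{lemma}\label{lem:geometry}
There are constants $\Lambda,a,\tau,\gamma$ and a constant integer $N$ such that the following hold for every model in $\PP$ and every node $u$. Let $\mathcal R=\{\rho(1+j/N):j=0,\dots,N\}$, and call $r\in\mathcal R$ \emph{admissible} for $u$ if $\min_{|s|=r}|F_u(s)|\ge a$.
\begin{enumerate}
\item $\sum_k\pi_{uk}^2\le\Lambda^2$.
\item Some $r\in\mathcal R$ satisfies $\min_{|s|=r}|F_u(s)|\ge3a$.
\item Let $r$ be admissible, $T=T^{(u,r)}$ and $D=\{k:d_k>0\}$. The entries of $T$ are bounded by a constant, and
\[
u\in D\subseteq\An(u),\qquad |D|\le N,\qquad \min_{k\in D}|\pi_{uk}|\ge\tau,\qquad \lMin(T_{DD})\ge\gamma .
\]
If $u$ is clean, then $\rank(T)=|D|$.
\end{enumerate}
\end{lemma}

\section{Estimation procedure}

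\subsection{Algorithm}\label{sec:alg}

We estimate by medians over blocks. Divide the observations into $b$ blocks of size $\lfloor n/b\rfloor$. Within each block, replace expectations by averages to obtain versions of $\min_{|s|=r}|F_u(s)|$ and of $T^{(u,r)}$. Then take medians across blocks, entry by entry. Let $r_u\in\mathcal R$ maximize the estimated minimum modulus, and let $\hat T^{(u)}$ be the estimate of $T^{(u,r_u)}$. Any quantity that is undefined on a given sample is set to zero.

Algorithm~\ref{alg:main} takes these matrices and a bound $\eta>0$ on their entrywise error. It maintains sets $A_u$ of certified ancestors. Corollary~\ref{cor:adjust}(i) turns $A_u$ into intervals for the effects of $u$, and an interval far from zero certifies $u$ as an ancestor of another node. Put $H=\lfloor4\Lambda^2/\tau^2\rfloor+2$. The algorithm stops with arbitrary output if some $|A_u|$ exceeds $H-2$ or a submatrix of $T^+$ that it uses is not positive definite.

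\begin{algorithm}[htb]
\caption{Intervals and adjustment sets for total effects}\label{alg:main}
\begin{algorithmic}[1]
\State Set $A_u=\emptyset$ for all $u$, and mark every node as pending
\While{some node $u$ is pending}
\State Unmark $u$; set $S=A_u\cup\{u\}$ and $T^+=\hat T^{(u)}+2H\eta I$
\State Set $I_{uu}=\{1\}$ and $I_{vu}=\{0\}$ for $v\in A_u$
\For{$v\notin S$}
\State Set $w=(T^+_{SS})^{-1}T^+_{Sv}$, $\ell=(T^+_{vv}-T^+_{vS}w)^{1/2}$ and $I_{vu}=[w_u-\ell,\,w_u+\ell]$
\State If $I_{vu}\cap(-\tau/2,\tau/2)=\emptyset$ and $u\notin A_v$, add $u$ to $A_v$ and mark $v$ as pending
\EndFor
\EndWhile
\State For each $u$, let $S_u$ be a largest set $S$ with $u\in S\subseteq A_u\cup\{u\}$ and $\lMin(\hat T^{(u)}_{SS})\ge\gamma/2$, or $\{u\}$ if there is none
\State \textbf{Return:} the intervals $I_{vu}$ and the sets $S_u$
\end{algorithmic}
\end{algorithm}

We call one pass through the while loop an update. For point estimation, we choose $r_u$ and $S_u$ from the first half of the sample. From the second half we form a new block estimate $\check T$ of $T^{(u,r_u)}$, and we set
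\begin{equation}\label{eq:estimator}
\hat\pi_{vu}=\big(\check T_{SS}^{-1}\check T_{Sv}\big)_u,\qquad S=S_u .
\end{equation}

\subsection{Deterministic statement}

\begin{condition}\label{con:sample}
For every $u$, the radius $r_u$ is admissible, and $\hat T^{(u)}$ is symmetric with every entry within $\eta$ of the corresponding entry of $T^{(u,r_u)}$.
\end{condition}

\begin{theorem}\label{thm:det}
Consider a model in $\PP$ and suppose Condition~\ref{con:sample} holds.
\begin{enumerate}
\item Algorithm~\ref{alg:main} ends after at most $Hp$ updates, and $\pi_{vu}\in I_{vu}$ for all $u,v$.
\item There is a constant $\eta_0$ such that the following holds if $\eta\le\eta_0$ and $u$ is clean. Every $I_{vu}$ has length at most $C\eta^{1/2}$. With $S=S_u$ and $T=T^{(u,r_u)}$, we have $S\subseteq\An(u)$ and
\[
\lMin(T_{SS})\ge\gamma/4,\qquad \pi_{vu}=(T_{SS}^{-1}T_{Sv})_u\quad\text{for all }v .
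\]
\end{enumerate}
\end{theorem}

\begin{proof}
For $|U|\le H$, the operator norm of $\hat T^{(u)}_{UU}-T_{UU}$ is at most $H\eta$. Hence
\begin{equation}\label{eq:sandwich}
T_{UU}+H\eta I\preceq T^+_{UU}\preceq T_{UU}+3H\eta I .
\end{equation}

(i) We show by induction over the updates that every computed interval contains its effect and that
\begin{equation}\label{eq:invariant}
A_u\subseteq\{k\ne u:|\pi_{uk}|\ge\tau/2\}\quad\text{for all }u .
\end{equation}
By Lemma~\ref{lem:geometry}(i), \eqref{eq:invariant} implies $|A_u|\le H-2$. It also implies $A_u\subseteq\an(u)$, so $\pi_{vu}=0$ for $v\in A_u$. For $v\notin S$, \eqref{eq:sandwich} applies to $U=S\cup\{v\}$, and $T^+_{UU}$ is positive definite. Extend $w$ by zeros. Corollary~\ref{cor:adjust}(i) gives
\[
(\pi_{vu}-w_u)^2\le(e_v-w)^TT^+(e_v-w)=\ell^2 .
\]
So $\pi_{vu}\in I_{vu}$, and $u$ is added to $A_v$ only if $|\pi_{vu}|\ge\tau/2$. This preserves \eqref{eq:invariant}. A node is updated once initially and at most once per addition to its set, hence at most $H$ times.

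(ii) Let $D_u$ be the set from Lemma~\ref{lem:geometry}(iii) for the radius $r_u$. Suppose first that $u$ is clean and that its last update has $D=D_u\subseteq S$. For $v\notin S$, let $w^*$ equal $T_{DD}^{-1}T_{Dv}$ on $D$ and zero elsewhere. Lemma~\ref{lem:geometry}(iii) gives $\|w^*\|_2\le C$ and $(e_v-w^*)^TT(e_v-w^*)=0$. The vector $w$ minimizes $(e_v-w)^TT^+(e_v-w)$ among vectors supported on $S$. So \eqref{eq:sandwich} yields
\[
\ell^2\le3H\eta\,(1+\|w^*\|_2^2).
\]
All final intervals $I_{vu}$ therefore have length at most $C_1\eta^{1/2}$ for a constant $C_1$. Choose $\eta_0$ with $C_1\eta_0^{1/2}<\tau/2$ and $H\eta_0\le\gamma/4$.

We now verify, by induction along a causal ordering, that the last update of each clean node $u$ has $D_u\subseteq S$. Let $k\in D_u\setminus\{u\}$. Then $k$ is a clean ancestor of $u$, so the final interval $I_{uk}$ is shorter than $\tau/2$. It contains $\pi_{uk}$, and $|\pi_{uk}|\ge\tau$, so it misses $(-\tau/2,\tau/2)$. Thus $k\in A_u$ at termination. The last update of $u$ uses the final set $A_u$, which completes the induction.

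Finally, $D_u$ is a candidate for $S_u$, because $\lMin(\hat T^{(u)}_{D_uD_u})\ge3\gamma/4$. Every candidate $S$ has $\lMin(T_{SS})\ge\gamma/4$, and hence $|S|\le\rank(T)=|D_u|$. So $|S_u|=\rank(T)$, and Corollary~\ref{cor:adjust}(ii) applies.
\end{proof}

Estimates for earlier nodes are used only to decide membership in $A_u$. This is why errors do not accumulate along the causal ordering.

\subsection{High-dimensional guarantees}

The following lemma is proved in Appendix~\ref{app:conc}.

\begin{lemma}\label{lem:conc}
There is a constant $C_0$ with the following property. Fix a model in $\PP$, nodes $u,j,l$ and $r\in\mathcal R$, and let $n\ge C_0b$. With probability at least $1-e^{-b/8}$, the block estimate of $\min_{|s|=r}|F_u(s)|$ has error at most $a$. If $r$ is admissible, then with probability at least $1-e^{-b/8}$ the block estimate of $T^{(u,r)}_{jl}$ has error at most $C_0(b/n)^{1/2}$.
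\end{lemma}

To run Algorithm~\ref{alg:main} at level $\delta$ on $n$ observations, take
\[
b=\big\lceil8\log\{2(N+1)p^3/\delta\}\big\rceil,\qquad \eta=C_0(b/n)^{1/2}.
\]
To compute \eqref{eq:estimator} at level $\delta$, run the algorithm at level $\delta/2$ on the first half and use $\lceil8\log(2H^2/\delta)\rceil$ blocks on the second half.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following hold for every $p$, every model in $\PP$, every $\delta\in(0,1/2]$ and every $n\ge C\log(p/\delta)$.
\begin{enumerate}
\item For each clean $u$ and each $v$, the estimator at level $\delta$ satisfies, with probability at least $1-\delta$,
\[
|\hat\pi_{vu}-\pi_{vu}|\le C\{\log(1/\delta)/n\}^{1/2}.
\]
\item The estimator at level $\delta/p^2$ satisfies, with probability at least $1-\delta$,
\[
\max_{u\text{ \rm clean}}\ \max_v\,|\hat\pi_{vu}-\pi_{vu}|\le C\{\log(p/\delta)/n\}^{1/2}.
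\]
\item With probability at least $1-\delta$, Algorithm~\ref{alg:main} at level $\delta$ returns intervals with $\pi_{vu}\in I_{vu}$ for all $u$ and $v$, clean or not, and $I_{vu}$ has length at most $C\{\log(p/\delta)/n\}^{1/4}$ whenever $u$ is clean.
\end{enumerate}
In particular, if $\Gamma=0$, the error and length bounds apply to all total effects.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:conc} to all nodes, radii and entries. There are at most $2(N+1)p^3$ events, so they all hold with probability at least $1-\delta$. By Lemma~\ref{lem:geometry}(ii), the estimated minimum modulus at $r_u$ is then at least $2a$, so $r_u$ is admissible. Thus Condition~\ref{con:sample} holds, and $\eta\le\eta_0$ if $C$ is large enough. Theorem~\ref{thm:det} gives (iii).

For (i), the same argument shows that the conclusions of Theorem~\ref{thm:det}(ii) hold for the first half with probability at least $1-\delta/2$. Condition on such a first half. The estimator uses at most $H^2$ entries of $\check T$. By Lemma~\ref{lem:conc}, with probability at least $1-\delta/2$ they all have error at most a constant times $\{\log(1/\delta)/n\}^{1/2}$. For $C$ large this is below $\gamma/(8H)$, so $\lMin(\check T_{SS})\ge\gamma/8$. The claim follows from the identity
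\[
\check T_{SS}^{-1}\check T_{Sv}-T_{SS}^{-1}T_{Sv}
=\check T_{SS}^{-1}\big\{(\check T_{Sv}-T_{Sv})-(\check T_{SS}-T_{SS})T_{SS}^{-1}T_{Sv}\big\}.
\]
Part (ii) follows from (i) by a union bound.
\end{proof}

\begin{remark}
An update of $u$ needs only the diagonal and at most $H$ columns of $\hat T^{(u)}$, so $O(p^2)$ entries are computed in all. The integrals can be evaluated by the trapezoidal rule with $O(\log n)$ nodes; see Appendix~\ref{app:conc}. The whole procedure thus takes $O(np^2\log n)$ arithmetic operations and evaluations of the exponential function.
\end{remark}

Structure recovery follows from Theorem~\ref{thm:main}. Part (ii) of the next corollary treats bounded in-degree, the setting of \citet{wang2018}, with no faithfulness or eigenvalue condition and with Gaussian confounding allowed.

\begin{corollary}\label{cor:graph}
Let $\Gamma=0$, let $t$ be the bound in Theorem~\ref{thm:main}(ii), and suppose that this bound holds.
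\begin{enumerate}
\item If $u\ne v$ and $|\hat\pi_{vu}|>t$, then $u\in\an(v)$. If $|\pi_{vu}|>2t$ for every edge $u\to v$, the transitive closure of these pairs is the ancestral relation of $G$.
\item Suppose $G$ has in-degree at most $J$. There are $C_J$, depending only on $J$ and $\Lambda$, and an estimator $\hat B$ such that $\max_{u,v}|\hat\beta_{vu}-\beta_{vu}|\le C_Jt$ whenever $t\le1/C_J$. Thresholding $\hat B$ then recovers $G$ if all edge weights exceed $2C_Jt$ in absolute value.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is immediate. For (ii), principal submatrices of $\Pi$ are unit triangular with entries bounded by $\Lambda$. So there is $c_J$ with $\|x\|_1\le c_J\|x\Pi\|_\infty$ for every row vector $x$ with at most $2J$ nonzero entries. Since $B\Pi=\Pi-I$, the $v$th row $B_{v\cdot}$ has $\ell_1$ norm at most $c_J\Lambda$. Let $\hat B_{v\cdot}$ minimize $\|\hat\Pi_{v\cdot}-e_v^T-x\hat\Pi\|_\infty$ over $x$ with at most $J$ nonzero entries. At $x=B_{v\cdot}$ this objective is at most $t(1+c_J\Lambda)$. The difference $x=\hat B_{v\cdot}-B_{v\cdot}$ therefore satisfies
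\[
\|x\|_1\le c_J\{2t(1+c_J\Lambda)+t\|x\|_1\},
\]
which gives the claim when $c_Jt\le1/2$.
\end{proof}

For inference on a single effect, run Algorithm~\ref{alg:main} at level $1/n$ on the first half, and use one block for the $m$ observations in the second half. Then $\hat\pi_{vu}$ is a smooth function of empirical averages. Let $\hat\sigma^2$ be its infinitesimal jackknife variance, defined in Appendix~\ref{app:clt}, where the next theorem is proved.

\begin{theorem}\label{thm:clt}
Let $n\to\infty$ with $\log p=o(n)$. Take any sequence of models in $\PP$ and of pairs $(u,v)$ with $u$ clean. Fix $\zeta\in(0,1)$, and let $z$ be the standard normal quantile of order $1-\zeta/2$. The interval
\[
\hat\pi_{vu}\pm z\,(\hat\sigma+m^{-1/8})\,m^{-1/2}
\]
has length $O_P(n^{-1/2})$ and asymptotic coverage at least $1-\zeta$. If $v\notin\An(u)$, then $m^{1/2}(\hat\pi_{vu}-\pi_{vu})/\hat\sigma$ converges in law to $N(0,1)$, and the coverage tends to $1-\zeta$.
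\end{theorem}

Because the sequence of models is arbitrary, the coverage is uniform over $\PP$.

\section{Lower bounds}

The rates above cannot be improved, even without hidden variables. The proof of the following theorem is in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
Let $1<\alpha\le2$ and $M>1$. There are $\nu_0,c>0$, depending only on $\alpha$ and $M$, such that the following hold for $\nu\le\nu_0$. In {\rm(i)--(iii)}, every estimator makes the stated error with probability at least $1/4$ under some model in $\PP_0$.
\begin{enumerate}
\item The error for $\pi_{21}$ is at least $cn^{-1/2}$. If $n\ge\log p$, the maximal error over all total effects is at least $c(\log p/n)^{1/2}$.
\item If $n\le c\log p$, the error for $\pi_{21}$ is at least $1/2$.
\item If $n\le c\,4^p$, the error for the direct effect $\beta_{p1}$ is at least $1/2$.
\item Let $n\ge\log p$, and consider intervals that cover all total effects simultaneously with probability at least $7/8$ under every model in $\PP$. Under some model in $\PP_0$, with probability at least $1/2$, one of them has length at least $c(\log p/n)^{1/4}$.
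\end{enumerate}
\end{theorem}

Parts (i) and (ii) together with Theorem~\ref{thm:main} determine the order of the minimax error for one effect. It is constant when $n\le c\log p$ and equals $n^{-1/2}$ when $n\ge C\log p$. Part (iv) shows that the fourth root in Theorem~\ref{thm:main}(iii) is the price of validity under arbitrary hidden sources.

\section{Discussion}

For total effects in a linear non-Gaussian model, the cost of not knowing the graph is a sample size of order $\log p$, regardless of its degree. This is consistent with the degree-dependent lower bound of \citet{oh2025}, which concerns the recovery of every edge.

The results have limitations. They are optimal in $n$ and $p$ for fixed $(\alpha,M,\nu,\rho)$, and the procedure uses these quantities. The constants in our proofs grow exponentially in a power of $\rho$. We make no claim about efficiency or about performance at moderate sample sizes. When $u$ is not clean, its intervals are valid but need not shrink, even if the effect is identified by other means, such as an instrument.

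The requirement $\alpha>1$ excludes some log-concave laws, including the Laplace and gamma laws. It cannot be relaxed to $\alpha=1$ in the class $\PP$. Indeed, let $\xi_1,\xi_2,\xi_3$ be independent centered Poisson variables, whose generating functions are entire and have no zeros. The vector $(\xi_1+\xi_2,\xi_1+\xi_3)$ arises with $\pi_{21}=1$ and $Z=(\xi_2,0)$, and also with $\pi_{21}=0$ and $Z=(\xi_1,\xi_1)$. We leave open whether dense models in $\PP_0$ permit the same rates when $\alpha=1$.

\begin{thebibliography}{99}

\bibitem[Auddy and Yuan(2023)]{auddy2023}
Auddy, A. and Yuan, M. (2023). Large dimensional independent component analysis: statistical optimality and computational tractability. arXiv:2303.18156.

\bibitem[Goyal et al.(2014)]{goyal2014}
Goyal, N., Vempala, S., and Xiao, Y. (2014). Fourier PCA and robust tensor decomposition. In \emph{Proc. 46th ACM Symposium on Theory of Computing}. arXiv:1306.5825.

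\bibitem[Hoyer et al.(2008)]{hoyer2008}
Hoyer, P.~O., Shimizu, S., Kerminen, A.~J., and Palviainen, M. (2008). Estimation of causal effects using linear non-Gaussian causal models with hidden variables. \emph{Internat. J. Approx. Reason.}, 49:362--378.

\bibitem[Jin et al.(2025)]{jin2025}
Jin, J., Mackey, L., and Syrgkanis, V. (2025). It's hard to be normal: the impact of noise on structure-agnostic estimation. In \emph{Advances in Neural Information Processing Systems 38}. arXiv:2507.02275.

\bibitem[Maathuis et al.(2009)]{maathuis2009}
Maathuis, M.~H., Kalisch, M., and B\"uhlmann, P. (2009). Estimating high-dimensional intervention effects from observational data. \emph{Ann. Statist.}, 37:3133--3164.

\bibitem[Mackey et al.(2018)]{mackey2018}
Mackey, L., Syrgkanis, V., and Zadik, I. (2018). Orthogonal machine learning: power and limitations. In \emph{Proc. 35th International Conference on Machine Learning}.

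\bibitem[Marcinkiewicz(1939)]{marcinkiewicz1939}
Marcinkiewicz, J. (1939). Sur une propri\'et\'e de la loi de Gauss. \emph{Math. Z.}, 44:612--618.

\bibitem[Oh et al.(2025)]{oh2025}
Oh, S., Han, S., and Park, G. (2025). Optimal estimation of linear non-Gaussian structure equation models. \emph{Proc. Mach. Learn. Res.}, 258:748--756.

\bibitem[Oh et al.(2026)]{oh2026}
Oh, S., Han, S., and Park, G. (2026). The statistical cost of causal discovery with feedback. arXiv:2609.34050.

\bibitem[Robins et al.(2003)]{robins2003}
Robins, J.~M., Scheines, R., Spirtes, P., and Wasserman, L. (2003). Uniform consistency in causal inference. \emph{Biometrika}, 90:491--515.

\bibitem[Shimizu et al.(2006)]{shimizu2006}
Shimizu, S., Hoyer, P.~O., Hyv\"arinen, A., and Kerminen, A. (2006). A linear non-Gaussian acyclic model for causal discovery. \emph{J. Mach. Learn. Res.}, 7:2003--2030.

\bibitem[Shimizu et al.(2011)]{shimizu2011}
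Shimizu, S., Inazumi, T., Sogawa, Y., Hyv\"arinen, A., Kawahara, Y., Washio, T., Hoyer, P.~O., and Bollen, K. (2011). DirectLiNGAM: a direct method for learning a linear non-Gaussian structural equation model. \emph{J. Mach. Learn. Res.}, 12:1225--1248.

\bibitem[Strieder and Drton(2023)]{strieder2023}
Strieder, D. and Drton, M. (2023). Confidence in causal inference under structure uncertainty in linear causal models with equal variances. arXiv:2309.04298.

\bibitem[Trefethen and Weideman(2014)]{trefethen2014}
Trefethen, L.~N. and Weideman, J.~A.~C. (2014). The exponentially convergent trapezoidal rule. \emph{SIAM Rev.}, 56:385--458.

\bibitem[Wang and Drton(2018)]{wang2018}
Wang, Y.~S. and Drton, M. (2018). High-dimensional causal discovery under non-Gaussianity. arXiv:1803.11273. Published in \emph{Biometrika}, 107:41--59, 2020.

\bibitem[Wang et al.(2023)]{wang2023}
Wang, Y.~S., Kolar, M., and Drton, M. (2023). Confidence sets for causal orderings. arXiv:2305.14506.

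\bibitem[Xiao et al.(2026)]{xiao2026}
Xiao, W., Fang, Y., Chen, H., Jia, S., Calhoun, V.~D., and Bi, Y. (2026). Identifiable but hard to estimate: rotation in equally spaced overcomplete ICA. arXiv:2611.11852.

\bibitem[Yeredor(2000)]{yeredor2000}
Yeredor, A. (2000). Blind source separation via the second characteristic function. \emph{Signal Process.}, 80:897--902.

\bibitem[Zhao(2026)]{zhao2026}
Zhao, R. (2026). How long must an honest confidence interval be after causal discovery? Benign and malignant weak edges. arXiv:2611.30256.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:zero}}\label{app:zero}

\begin{proof}
If $\E\exp(|\xi|^\alpha)\le M$, then Young's inequality gives
\begin{equation}\label{eq:growth}
|F_\xi(s)|\le M\exp\big(|s|^{\alpha/(\alpha-1)}\big).
\end{equation}
Suppose the lemma fails. Then there are centered variables $\xi_j$ that obey the tail bound, lie at distance at least $\nu$ from every centered Gaussian law, and have $F_{\xi_j}\neq0$ on $|s|<j$. Along a subsequence they converge in law to some $\xi$ that obeys the same tail bound. By uniform integrability, $\xi$ is centered, the convergence holds in Wasserstein-$1$ distance, and $F_{\xi_j}\to F_\xi$ pointwise. By \eqref{eq:growth} and Montel's theorem, this last convergence is locally uniform.

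Since $F_\xi(0)=1$, Hurwitz's theorem shows that $F_\xi$ has no zeros. It has finite order by \eqref{eq:growth}, so it is the exponential of a polynomial by Hadamard's theorem. The theorem of \citet{marcinkiewicz1939} states that such a polynomial has degree at most two if its exponential is a characteristic function. Hence $\xi$ is Gaussian, possibly degenerate, which is a contradiction.
\end{proof}

For an explicit radius, suppose that $\log F_\xi(s)\le Ks^2$ for real $s$ and that $\xi$ has a cumulant $\kappa_j\ne0$ with $j\ge3$. If $F_\xi$ has no zero in $|s|<R$, then $\log F_\xi$ is holomorphic there, with real part at most $KR^2$. The Borel--Carath\'eodory bound on Taylor coefficients gives $|\kappa_j|/j!\le2KR^{2-j}$. So there is a zero in $|s|<\rho$ for every $\rho>(2Kj!/|\kappa_j|)^{1/(j-2)}$.

\section{Proof of Lemma~\ref{lem:geometry}}\label{app:geometry}

\begin{proof}
Put $L=M\exp\{(8\rho)^{\alpha/(\alpha-1)}\}$, and define
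\[
N=\lceil\log_2L\rceil,\quad 3a=L^{-2}(12N)^{-N},\quad \Lambda^2=\frac{2eM}{\nu^2},\quad \tau=\frac1{4eM\rho},\quad \gamma=\Big(\frac{\tau}{N^{1/2}\Lambda^2}\Big)^{2N}.
\]

(i) Since $|x|\le1+|x|^\alpha$, we have $\E e^{|Y_u|}\le eM$ and $\E Y_u^2\le2eM$. Condition~\ref{con:nongauss} with $\sigma=0$ gives $\var(\eps_k)\ge(\E|\eps_k|)^2\ge\nu^2$. Now use $\E Y_u^2\ge\sum_k\pi_{uk}^2\var(\eps_k)$. In particular, $\Lambda\ge1$.

(ii) We have $F_u(0)=1$, and $|F_u|\le L$ on $|s|\le8\rho$ by \eqref{eq:growth}. By Jensen's formula, $F_u$ has at most $N$ zeros in $|s|\le R$, where $R=4\rho$. The $N+1$ annuli $\big||s|-r\big|<\rho/(2N)$, $r\in\mathcal R$, are disjoint and lie in this disc. So one of them contains no zero; let $r$ be its radius. Write
\[
F_u(s)=g(s)\prod_j\frac{R(s-z_j)}{R^2-\bar z_js},
\]
where the $z_j$ are the zeros in $|s|<R$. Then $g$ has no zeros in $|s|<R$, $|g|\le L$ there by the maximum principle, and $|g(0)|\ge1$. Harnack's inequality for the nonnegative harmonic function $\log L-\log|g|$ shows that this function is at most $3\log L$ on $|s|\le R/2$. Thus $|g|\ge L^{-2}$ on $|s|=r$. On that circle, $|s-z_j|\ge\rho/(2N)$ and $|R^2-\bar z_js|\le3R^2/2$. Each factor in the product therefore has modulus at least $1/(12N)$, and $|F_u|\ge3a$.

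(iii) On $|s|=r$, the numerators in \eqref{eq:tilt} are bounded by Condition~\ref{con:tail}, and $|F_u|\ge a$. So the entries of $T$ are bounded. Theorem~\ref{thm:identity} gives $u\in D$. The function $F_u$ is the product of the generating functions of the summands of $Y_u$, so $|D|\le\sum_kd_k\le N$.

For $|z|\le1/(2eM)$, convexity gives
\[
|F_{\eps_k}(z)-1|\le\E\big(e^{|z||\eps_k|}-1\big)\le|z|\,\E e^{|\eps_k|}\le1/2 .
\]
If $k\in D$, then $F_{\eps_k}$ has a zero of modulus less than $2\rho|\pi_{uk}|$. Hence $|\pi_{uk}|\ge\tau$, and so $D\subseteq\An(u)$. Taking $k=u$ shows that $\tau\le1$.

Let $X=(\pi_{jk}/\pi_{uk})_{j,k\in D}$. By \eqref{eq:identity}, $T_{DD}\succeq XX^T$. The matrix $X$ is triangular after reordering, with diagonal entries $1/\pi_{uk}$, so $|\det X|\ge\Lambda^{-N}$. By (i), its operator norm is at most $N^{1/2}\Lambda/\tau$. Its smallest singular value is therefore at least $\Lambda^{-N}(N^{1/2}\Lambda/\tau)^{-N}=\gamma^{1/2}$. If $u$ is clean, the second sum in \eqref{eq:identity} is empty, and $\rank(T)=|D|$.
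\end{proof}

\section{Proof of Lemma~\ref{lem:conc}}\label{app:conc}

\begin{proof}
Fix $u$ and a set $U\subseteq V$ with $|U|\le H$. For $y\in\R^p$, let $f_y(s)$ be $e^{sy_u}$ times the outer product of the vector $(1,y_U)$ with itself. Index its rows and columns by $\{0\}\cup U$. Let $\mu=\E f_Y$, and let $\hat\mu$ be the average of $f_Y$ over $m$ observations. Write $\|f\|$ for the largest modulus of an entry of $f(s)$ on $|s|\le3\rho$. By Condition~\ref{con:tail}, each moment of $\|f_Y\|$ is bounded uniformly over $\PP$.

If $g$ is an entry of $\hat\mu-\mu$, Cauchy's formula gives
\[
\sup_{|s|\le3\rho}|g(s)|^2\le\frac{16}{2\pi}\int_0^{2\pi}|g(4\rho e^{i\theta})|^2\,d\theta .
\]
At each point of the larger circle, $\E|g|^2\le C/m$, again by Condition~\ref{con:tail}. Hence
\begin{equation}\label{eq:L2}
\E\|\hat\mu-\mu\|^2\le C/m .
\end{equation}
Since $\mu_{00}=F_u$, the error in the minimum modulus is at most $\|\hat\mu-\mu\|$. Moreover,
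\begin{equation}\label{eq:Psi}
T_{UU}=\Psi(\mu)=-\frac1{2\pi i}\oint_{|s|=r}s\Big(\frac{\mu_{UU}}{\mu_{00}}-\frac{\mu_{U0}\mu_{0U}}{\mu_{00}^2}\Big)ds ,
\end{equation}
and the estimate from one block is $\Psi(\hat\mu)$. It is real, because $\hat\mu(\bar s)$ is the conjugate of $\hat\mu(s)$. If $r$ is admissible, then on the ball of radius $a/2$ about $\mu$ the $(0,0)$ entry has modulus at least $a/2$ on the circle. So $\Psi$ has first and second derivatives bounded by a constant on this ball.

Now take $U=\{j,l\}$ and $m=\lfloor n/b\rfloor\ge n/(2b)$. Call a block good if $\|\hat\mu-\mu\|\le C(b/n)^{1/2}$. By \eqref{eq:L2} and Markov's inequality, $C$ can be chosen so that each block is good with probability at least $3/4$. If $C_0$ is large enough, a good block has $\|\hat\mu-\mu\|\le a/2$ and satisfies both asserted error bounds. By Hoeffding's inequality, more than half of the blocks are good with probability at least $1-e^{-b/8}$. The medians then satisfy the same bounds.
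\end{proof}

The argument tolerates discretization. On a good block, $\hat\mu$ has a bounded derivative on $|s|\le5\rho/2$. A grid of constant size therefore gives the minimum modulus to within $a/2$. For admissible $r$, the integrand in \eqref{eq:Psi} is holomorphic and bounded on an annulus of constant width about the circle. For such integrands the error of the trapezoidal rule decays geometrically in the number of nodes \citep{trefethen2014}, so $C\log n$ nodes give an error below $1/n$.

\section{Proof of Theorem~\ref{thm:clt}}\label{app:clt}

\begin{proof}
Since $\log(pn)=o(n)$, the conclusions of Theorem~\ref{thm:det}(ii) hold for the first half with probability tending to one. Condition on such a first half; all bounds below are uniform in it. Let $S=S_u$ and $U=S\cup\{v\}$, and use the notation of Appendix~\ref{app:conc}. Define
\[
\Phi(\mu)=\big\{\Psi(\mu)_{SS}^{-1}\,\Psi(\mu)_{Sv}\big\}_u ,
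\]
so that $\pi_{vu}=\Phi(\mu)$ and $\hat\pi_{vu}=\Phi(\hat\mu)$. Because $\lMin(T_{SS})\ge\gamma/4$, the map $\Phi$ has bounded first and second derivatives on a ball of constant radius about $\mu$. Put
\[
\phi(y)=\Phi'(\mu)[f_y-\mu],\qquad \hat\phi(y)=\Phi'(\hat\mu)[f_y-\hat\mu],\qquad \sigma^2=\E\phi(Y)^2 .
\]
We define $\hat\sigma^2$ as the average of $\hat\phi^2$ over the second half. The variable $\phi(Y)$ is centered, and each of its moments is uniformly bounded. By Taylor's theorem and \eqref{eq:L2},
\[
m^{1/2}(\hat\pi_{vu}-\pi_{vu})=m^{-1/2}\sum_{i=1}^m\phi(Y^{(i)})+O_P(m^{-1/2}),
\]
where the $Y^{(i)}$ are the observations in the second half. When $\hat\mu$ lies in the ball, $|\hat\phi(y)-\phi(y)|\le C\|\hat\mu-\mu\|(1+\|f_y\|)$. It follows that $\hat\sigma^2=\sigma^2+O_P(m^{-1/2})$, which gives the claim on the length.

If $\sigma\ge m^{-1/7}$, then $\hat\sigma/\sigma\to1$ in probability, and the Berry--Esseen bound $C\sigma^{-3}m^{-1/2}$ tends to zero. The studentized estimator is then asymptotically standard normal. If $\sigma<m^{-1/7}$, Chebyshev's inequality gives $m^{1/2}(\hat\pi_{vu}-\pi_{vu})=o_P(m^{-1/8})$, and the coverage tends to one. In both cases the asymptotic coverage is at least $1-\zeta$.

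It remains to bound $\sigma$ from below when $v\notin\An(u)$. The map $\Phi$ is linear in $(\mu_{Sv},\mu_{0v})$ and does not involve $\mu_{vv}$. Hence $\phi(y)=y_vg(y_S)+g_0(y_S)$ for some function $g_0$, where
\[
g(y_S)=\Big\{-\frac{1}{2\pi i}\,T_{SS}^{-1}\oint_{|s|=r_u}\frac{s\,e^{sy_u}}{\mu_{00}}\Big(y_S-\frac{\mu_{S0}}{\mu_{00}}\Big)ds\Big\}_u .
\]
By \eqref{eq:Psi}, $\E\{Y_ug(Y_S)\}=(T_{SS}^{-1}T_{Su})_u=1$. The Cauchy--Schwarz inequality gives $\E g(Y_S)^2\ge1/(2eM)$. Since $S\subseteq\An(u)$ and $v\notin\An(u)$, the error $\eps_v$ is independent of $(Y_S,Y_v-\eps_v)$. Therefore $\sigma^2\ge\var(\eps_v)\,\E g(Y_S)^2\ge\Lambda^{-2}$. The first case above applies, and the term $m^{-1/8}$ is negligible.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

\begin{proof}
Let $\xi=\theta(R+X)$, where $R$ is a uniform sign and $X$ is an independent standard normal variable. Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$. Choose $\theta>0$ so small that every combination of three copies with coefficients in $[-2,2]$ satisfies Condition~\ref{con:tail}. Let $\nu_0>0$ be the smaller of the distances of $\xi_1$ and $\xi_1+\xi_2$ from the centered Gaussian laws. All models below have $Z=0$ and lie in $\PP$. Coordinates that are not specified are further independent copies of $\xi$. We use two standard facts.

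First, let $P_1,\dots,P_k$ have likelihood ratios $L_j$ with respect to $Q$. Suppose $\E_QL_iL_j=1$ for $i\ne j$ and $\E_QL_j^2\le1+\Delta$. The uniform mixture $\bar P$ of the $P_j^n$ satisfies $\chi^2(\bar P,Q^n)\le\{(1+\Delta)^n-1\}/k$. Since $(2k)^{1/8}-1\le k/4$ and $\mathrm{TV}\le(\chi^2)^{1/2}/2$,
\begin{equation}\label{eq:mixture}
n\Delta\le\tfrac18\log(2k)\quad\Longrightarrow\quad \mathrm{TV}(\bar P,Q^n)\le1/4 .
\end{equation}

Second, let $(O,W)$ be independent of $\xi$, with $W$ scalar. Let $W'$ be a conditionally independent copy of $W$ given $O$. Then
\begin{equation}\label{eq:shift}
1+\chi^2\big\{(O,tW+\xi),\,(O,\xi)\big\}\le\E\exp(t^2WW'/\theta^2).
\end{equation}
With $\theta X$ in place of $\xi$, this is an identity, obtained by integrating a product of two Gaussian likelihood ratios. Adding the independent term $\theta R$ cannot increase the divergence.

(i) Under $Q$, all coordinates are independent copies of $\xi$. For $j\le k=\lfloor p/2\rfloor$, let $P_j$ add the edge $2j-1\to2j$ with weight $t$. Different $L_j$ depend on independent pairs of coordinates. By \eqref{eq:shift} with $O=W=\xi_1$, we may take $\Delta=Ct^2$ for small $t$. So \eqref{eq:mixture} applies with $t$ a small multiple of $(\log p/n)^{1/2}$. An estimator with maximal error below $t/2$ distinguishes $Q$ from every $P_j$, while the two error probabilities of any test sum to at least $3/4$. This proves the second claim. The first follows in the same way with $k=1$.

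(ii) Under $Q$, let $(Y_1,Y_2)=(\xi_1+\xi_2,\xi_1+\xi_3)$. For $j\ge3$, let $P_j$ set $Y_j=\xi_1$, and let $P_j'$ set $Y_j=\xi_2$. Both are in $\PP_0$. Under $P_j$, the equations are $Y_1=Y_j+\xi_2$ and $Y_2=Y_j+\xi_3$, so $\pi_{21}=0$. Under $P_j'$, they are $Y_1=Y_j+\xi_1$ and $Y_2=Y_1-Y_j+\xi_3$, so $\pi_{21}=1$.

Within either family, the likelihood ratios are conditionally independent under $Q$ given $(Y_1,Y_2)$, with conditional mean one. To bound their second moments, reveal the sign part and the Gaussian part of each coordinate separately. The sign part contributes a factor of at most $2$. The Gaussian part contributes $1/(1-2/3)=3$, because the squared multiple correlation of $X_1$, or of $X_2$, with $(X_1+X_2,X_1+X_3)$ is $2/3$. So $\Delta=5$ is valid. If $n\le c\log p$, then \eqref{eq:mixture} with $k=p-2$ puts the two mixtures within total variation $1/2$ of each other, and the claim follows.

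(iii) Let $Y_1=\xi_1$ and $Y_j=2\xi_{j-1}+\xi_j$ for $1<j<p$. Under $Q$, let $Y_p=\xi_p$. Under $P_1$, let $Y_p=t\xi_{p-1}+\xi_p$ with $t=(-2)^{2-p}$. Solving the recursion gives
\[
t\xi_{p-1}=\sum_{j<p}(-2)^{1-j}Y_j .
\]
So $\beta_{p1}$ equals $0$ under $Q$ and $1$ under $P_1$. By \eqref{eq:shift} with $O=(\xi_1,\dots,\xi_{p-1})$ and $W=\xi_{p-1}$, we may take $\Delta=C4^{-p}$. Now apply \eqref{eq:mixture} with $k=1$.

(iv) Under $Q$, let the pairs $(Y_{2j-1},Y_{2j})$, $j\le k=\lfloor p/2\rfloor$, be independent copies of $(\xi_1+\xi_2,\xi_3)$. This is a model in $\PP_0$ with no edges. Under $P_j$, replace the $j$th pair by
\[
\big(\xi_1+\xi_2,\ t(\xi_1-\xi_2)+\xi_3\big).
\]
This is a model in $\PP$ with errors $\xi_1,\xi_3$, hidden source $\xi_2$ and total effect $t$. Given $O=\xi_1+\xi_2$, the variable $W=\xi_1-\xi_2$ is symmetric. For small $t$, the right side of \eqref{eq:shift} is therefore
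\[
\E\cosh(t^2WW'/\theta^2)\le1+Ct^4 ,
\]
since $W$ and $W'$ are sub-Gaussian. So \eqref{eq:mixture} applies with $t=c(\log p/n)^{1/4}$. Under $\bar P$, some interval $I_{2j,2j-1}$ contains $t$ with probability at least $7/8$. Under $Q^n$ this has probability at least $5/8$, and all these intervals contain $0$ with probability at least $7/8$. Hence, with $Q^n$-probability at least $1/2$, one of them has length at least $t$.
\end{proof}

\end{document}
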